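\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\ee}{{\mathsf e}}
\newcommand{\la}{\lessapprox}
\newcommand{\zz}{\langle z\rangle}

\begin{document}

\title[On the Failure of Scattering in the Energy Space]
{On the Failure of Scattering in the Energy Space for the Defocusing Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $p<3$ close enough to $3$, the equation
$$\de_t^2u-\Delta u+|u|^{p-1}u=0,\quad (t,x)\in\R\times\R^3,$$
has finite energy solutions which do not scatter, although the nonlinearity is defocusing and of short range. Along a sequence of times, all but an arbitrarily small fraction of the energy lies in a narrow beam which falls further and further behind the light cone. It follows that the radiated energy admits no lower bound by a fixed multiple of the total energy.
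\end{abstract}

\maketitle

We consider real solutions of the Cauchy problem
\begin{equation}\label{nlw}
\de_t^2u-\Delta u+|u|^{p-1}u=0,\quad (u,\de_tu)(0)\in(\dot H^1\cap L^{p+1})\times L^2,\quad (t,x)\in\R\times\R^3,
\end{equation}
with $1<p\le5$. They are global and conserve the energy
$$E(u)=\int_{\R^3}\Big(\frac12|\nabla_{t,x}u|^2+\frac{|u|^{p+1}}{p+1}\Big)dx$$
(see \cite{GV1} for $p<5$). One says that $u$ scatters if there is a free wave $v$ of finite energy such that
\begin{equation}\label{scatt}
\lim_{t\to\infty}\|\nabla_{t,x}(u-v)(t)\|_{L^2(\R^3)}=0.
\end{equation}

For $p=5$ every solution scatters (see \cite{BS} and \cite{BG}). In the long range case $p\le2$ scattering fails (see \cite{Gl}). Between these values the known results ask for more than finite energy. Data with finite weighted energy scatter for $3\le p<5$ (see \cite{St} and \cite{GV2}). This was extended below $p=3$ in \cite{Pe}, and down to $p>2.3542$ in \cite{Ya1} and \cite{Ya2}. For $3\le p<5$ the weights were much weakened in \cite{Sh1} and \cite{Sh2}, and in \cite{Sh1} radial solutions of finite energy are shown to scatter outside every light cone.

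This leaves the question of asymptotic completeness in the energy space: does the short range condition $p>2$ imply \eqref{scatt} for all solutions of \eqref{nlw}? As far as we know, the answer was not known for any $p\in(2,5)$.

A second question is suggested by the work of Vega and Visciglia \cite{VV1}, \cite{VV2}. They showed that, for linear Schr\"odinger equations, the flux of a solution at infinity bounds the norm of the datum from below. For \eqref{nlw} the corresponding quantity is the radiated energy
$$E_{rad}(u)=\sup_{A>0}\ \lim_{t\to\infty}\int_{|x|>t-A}\Big(\frac12|\nabla_{t,x}u|^2+\frac{|u|^{p+1}}{p+1}\Big)dx,$$
where the limit exists by monotonicity. One may ask whether there is $c>0$ such that
\begin{equation}\label{reverse}
E_{rad}(u)\ge c\,E(u)\quad\text{for all solutions of \eqref{nlw}.}
\end{equation}

We shall see that both questions have a negative answer.

\vspace{0.1cm}

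\noindent{\bf Notation.} We write $x=(y,x_3)$ with $y=(y_1,y_2)$, and $e_1=(1,0)$. We use the null coordinates
$$s=t-x_3,\qquad\tau=(t+x_3)/2,$$
in which $dt\,dx=ds\,d\tau\,dy$ and $\Box=\de_t^2-\Delta=2\de_s\de_\tau-\Delta_y$. We set
$$f(u)=|u|^{p-1}u,\quad F(u)=\frac{|u|^{p+1}}{p+1},\quad\ee(u)=\frac12|\nabla_yu|^2+F(u),\quad\nu=\frac{3-p}{p-1},$$
and $\zz=(1+z^2)^{1/2}$. We fix an even function $\chi\in C_0^\infty((-2,2))$, equal to $1$ on $[-1,1]$ and non-increasing on $\R^+$. Finally
$$\Omega(t)=\{x\in\R^3:\ |y|\le t^{2/3},\ |x|\le t-t^{1/200}\}.$$

\vspace{0.1cm}

Our main result is the following.

\begin{thm}\label{main}
There is $p_0\in(2,3)$ with the following property. For every $p\in(p_0,3)$, $E>0$ and $\ep>0$ there is a solution $u$ of \eqref{nlw} with $E(u)=E$ and
\begin{equation}\label{beam}
\limsup_{t\to\infty}\frac12\int_{\Omega(t)}|\nabla_{t,x}u(t,x)|^2dx\ge(1-\ep)E.
\end{equation}
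\end{thm}

\begin{remark}
The number $p_0$ comes from the proof and is close to $3$. We prove nothing for $2<p\le p_0$, for $3\le p<5$, or for radial solutions. In the range of the theorem, the weights in \cite{Pe}, \cite{Ya1} and \cite{Ya2} cannot be removed.
\end{remark}

\begin{remark}
The solution consists of a beam which moves along the $x_3$ axis, and of infinitely many small oscillating waves which come from the opposite direction. The small waves act on the beam as lenses and semi-transparent mirrors. A lens of width $h$ costs an energy of order $h^{-2\nu}$, which is summable over dyadic $h$ exactly when $p<3$. At the $n$-th stage the beam is split in two and one half is delayed by $2^n$. Its length doubles, and this keeps its amplitude so low that it hardly interacts with itself.
\end{remark}

\begin{remark}
One ingredient comes from \cite{VV1}. There the identity given by the multiplier $\nabla\psi\cdot\nabla+\frac12\Delta\psi$ (see also \cite{Mo} and \cite{BRV}) is used with weights $\psi$ of linear growth, dilated until the term $\Delta^2\psi$ is negligible. An explicit large time profile then produces a lower bound for the local energy. We use the same multiplier in the variable $y$, in which the wave equation is a family of Schr\"odinger equations. The identity shows that the uncontrolled part of the solution cannot remain in the beam. The comparison with an explicit profile then gives \eqref{beam}, and no stability estimate is needed.

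Some other ideas are borrowed. Yafaev obtained new scattering channels by confining a wave to a narrow region with a slowly decaying potential (see \cite{Yaf}). The averaging of fast oscillations is usual in nonlinear geometric optics \cite{JMR}, the lens calculus is that of \cite{KL}, and the doubling rule is the recursion of Golay, Rudin and Shapiro \cite{Go}, \cite{Ru}. The pairing of a nonlinear wave with a linear one is used in \cite{Gl}.
\end{remark}

Theorem \ref{main} answers the two questions above.

\begin{cor}\label{noscatt}
Let $u$ be as in theorem \ref{main}, with $\ep<1$. Then $E_{rad}(u)\le\ep E(u)$, and every free wave $v$ of finite energy satisfies
$$\limsup_{t\to\infty}\frac12\|\nabla_{t,x}(u-v)(t)\|^2_{L^2(\R^3)}\ge(1-\ep)E(u).$$
In particular, for $p_0<p<3$ there are solutions of any positive energy which do not scatter, and \eqref{reverse} is false.
\end{cor}

In section \ref{secsmooth} we derive the smoothing estimate, and in section \ref{secprofile} we construct the profile. Theorem \ref{main} is proved in section \ref{secmain} and corollary \ref{noscatt} in section \ref{secappl}.

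\section{A smoothing estimate in null coordinates}\label{secsmooth}

From now on $5/2\le p<3$. We shall prescribe the solution on two null half planes (see \cite{Ho} for the linear theory).

\begin{lem}\label{goursat}
Let $b(\tau,y)$ and $u_0(s,y)$ belong to $C_0^\infty((0,\infty)\times\R^2)$. There is a solution $u$ of \eqref{nlw} with $u=b$ on $\{s=0,\tau>0\}$ and $u=u_0$ on $\{\tau=0,s>0\}$. It satisfies
\begin{equation}\label{energy}
E(u)=\mathcal F+\frac12\int|\de_\tau b|^2d\tau dy+\frac12\int\ee(u_0)\,dsdy,
\end{equation}
where $\mathcal F=\int\ee(b)\,d\tau dy+\int|\de_su_0|^2dsdy$. Moreover, for a.e.\ $\tau>0$ and a.e.\ $s>0$ respectively,
\begin{equation}\label{flux}
\int_0^\infty\!\!\int_{\R^2}|\de_su|^2dyds\le\mathcal F,\qquad\int_0^\infty\!\!\int_{\R^2}\ee(u)\,dyd\tau\le\mathcal F.
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Let $B=b+u_0$ and $\mathcal Q=\{s>0,\tau>0\}=\{t>|x_3|\}$. We solve
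$$\Box v=1_{\mathcal Q}\big(\Delta_yB-f(B+v)\big)$$
with zero data at $t=0$. Since $f$ is locally Lipschitz from $H^1$ to $L^2$, Picard iteration gives a local solution in $C(H^1)\cap C^1(L^2)$. All the iterates are supported in $\overline{\mathcal Q}\cap\{|x|\le t+C\}$. Since $2(p-1)\le p+1$, we have $\|\Box v+f(v)\|_{L^2}\le C(1+E(v))^{1/2}$ on bounded time intervals, and so $v$ is global.

The function $B+v$ solves the equation in $\mathcal Q$ and has the required traces. For large $t$ the support of $B$ lies inside $\mathcal Q$, so $B+v$ is then a solution on all of $\R^3$. Let $u$ be its continuation to all times. By finite speed of propagation, $u=B+v$ in $\mathcal Q$.

The multipliers $u_s$ and $u_\tau$ give
$$\de_\tau u_s^2+\de_s\ee(u)=\mathrm{div}_y(u_s\nabla_yu),\qquad\de_su_\tau^2+\de_\tau\ee(u)=\mathrm{div}_y(u_\tau\nabla_yu).$$
Integrating the first identity over rectangles in $(s,\tau)$ we get \eqref{flux}. Adding to it one half of the second and integrating over $\mathcal Q\cap\{t<T\}$, with $T$ large, we get \eqref{energy}. These computations are justified by convolving $v$ with a smooth kernel supported in the forward light cone. This preserves the support, and $v$ and $\Box v$ are approximated in $C(H^1)\cap C^1(L^2)$ and in $L^2$, locally in time.
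\hfill$\Box$

\vspace{0.1cm}

We shall take $b=a(\tau,y)\cos\Lambda\tau$, with $a\ge0$ and $\Lambda$ large. The averaged nonlinearity is described by
$$g(a,z)=\frac1{2\pi}\int_0^{2\pi}f(a\cos\theta+z)\,d\theta,\qquad G(a,z)=\int_0^zg(a,z')\,dz',$$
$$K=zg-2G,\qquad W=g_z(a,0)=c_pa^{p-1},\quad c_p>0.$$

\begin{lem}\label{average}
For $a\ge0$ and $z\in\R$ we have
$$0\le g_z-W\le p|z|^{p-1},\qquad G\ge0,\qquad G_a\ge0,\qquad K\ge c\,z^4(a+|z|)^{p-3},$$
where $c>0$ is an absolute constant.
\end{lem}

\noindent{\bf Proof.}
Put $\alpha=a\cos\theta$. The average is invariant under $\alpha\to-\alpha$, so $g$ is odd in $z$. Since $1\le p-1\le2$,
$$|\alpha|^{p-1}\le\tfrac12\big(|\alpha+z|^{p-1}+|\alpha-z|^{p-1}\big)\le(\alpha^2+z^2)^{\frac{p-1}2}\le|\alpha|^{p-1}+|z|^{p-1},$$
which gives the first claim. The function $G_{zz}=g_z\ge0$ is even and convex in $a$, hence non-decreasing for $a\ge0$. As $G=G_z=0$ at $z=0$, the next two claims follow. Finally, for $z>0$, $g_{zz}$ is the average of $\frac12\int_{\alpha-z}^{\alpha+z}f'''$, so $g_{zz}\ge c\,z(a+z)^{p-3}$. We conclude because $K_{zz}=zg_{zz}$ and $K=K_z=0$ at $z=0$.
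\hfill$\Box$

\vspace{0.1cm}

Suppose that $u=b+z$ solves the equation for $s>0$, where $b$ is extended independently of $s$. Then
\begin{equation}\label{zeq}
\Box z+g(a,z)=N,\qquad N=\tilde N(\Lambda\tau,\tau,y,z),
\end{equation}
where $\tilde N(\theta,\tau,y,z)=\cos\theta\,\Delta_ya+g(a,z)-f(a\cos\theta+z)$ has mean zero in $\theta$.

Let $L,Q\ge2$ and let $I$ be an interval of length at most $2$. A smooth function $a\ge0$ with compact support $S\subset I\times\R^2$ is called an \emph{$(L,Q)$-screen} if:
\begin{enumerate}
\item $a=0$ when $\mathrm{dist}(\tau,\de I)\le1/Q$, and the sections $\tau=\text{const}$ of $S$ have area at most $Q$;
\item $|\de_y^\alpha a|\le Q$ and $|\de_\tau\de_y^\alpha a|\le Q\sqrt L$ for $|\alpha|\le3$;
\item $(y_2-c_0)\,\de_{y_2}a\le0$ for some constant $c_0$ with $|c_0|\le Q$.
\end{enumerate}
The case $a=0$ is allowed. An \emph{$(L,Q)$-tube} is a set
$$\mathcal T=\{(\tau,y):\ \tau\in I,\ |y-Y(\tau)e_1|\le Q\},\qquad Y\text{ affine},\quad|\dot Y|\le Q\sqrt L.$$

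\begin{prop}\label{smooth}
Let $a$ be an $(L,Q)$-screen, $\mathcal T$ an $(L,Q)$-tube, and $\Lambda\ge L^{24}$. Let $z\in H^1_{loc}\cap L^6_{loc}$ solve \eqref{zeq} for $s>0$, $\tau\in I$. Assume that $z=0$ on $s=0$, that its support is bounded when $s$ is bounded, and that for a.e.\ $\tau$ and a.e.\ $s$ respectively
\begin{equation}\label{zflux}
\int_0^\infty\!\!\int_{\R^2}z_s^2\,dyds\le Q,\qquad\int_I\int_{\R^2}\big(|\nabla_yz|^2+|z|^{p+1}\big)dyd\tau\le Q.
\end{equation}
Then there is an absolute constant $C_0$ such that
\begin{equation}\label{gain}
\int_0^L\!\!\int_{\mathcal T}|z|^{p-1}|z_s|\le C_0Q^{C_0}L^{\frac12-\frac1{72}},
\end{equation}
\begin{equation}\label{osc}
\Big|\int_0^L\!\!\int_{I\times\R^2}N\Psi\Big|\le C_0Q^{C_0}L^{-20}\big(\|\Psi\|_\infty+\|\Psi_\tau\|_\infty\big)\quad\forall\,\Psi\in C^1,
\end{equation}
\begin{equation}\label{slice}
\int_{I\times\R^2}|N|+\int_{\mathcal T}|z|^{2p-2}\le C_0Q^{C_0}\quad\text{for a.e. }s>0.
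\end{equation}
\end{prop}

\begin{remark}
The bounds \eqref{zflux} alone give \eqref{gain} with $L^{1/2}$ on the right. The whole construction rests on the gain of a fixed power of $L$.
\end{remark}

\noindent{\bf Proof.}
We write $A\la B$ for $A\le CQ^CB$ with $C$ absolute. Extended by zero to $s<0$, $z$ satisfies $\Box z\in L^2_{loc}$, and the same will hold for the function $\zeta$ below. The multiplier identities are therefore justified by convolution, as in lemma \ref{goursat}.

Since $2<p<3$, we have
\begin{equation}\label{Nbounds}
|\tilde N|+|\nabla_y\tilde N|+L^{-1/2}|\de_\tau\tilde N|\la\zz^{p-1}1_S,\qquad|\de_z\tilde N|\la\zz1_S,
\end{equation}
and also $G+K\la1_S+|z|^{p+1}$ and $|G_a|\la\zz^p$. With \eqref{zflux} this gives \eqref{slice}, and $\|N\|_{L^2(0<s<3L)}\la L^{1/2}$. Moreover $\|z(s,\tau,\cdot)\|_{L^2_y}^2\le Qs$.

\vspace{0.1cm}

\emph{Step 1: the derivative in $\tau$.} Let $q(\tau)=\min\{1,Q\,\mathrm{dist}(\tau,\de I)\}$, so that $q=1$ on $S$. Let $L'\in\{2L,3L\}$ and $\omega=(1-s/L')_+$. Suppose that $\zeta=0$ on $s=0$, and that on $0<s<L'$
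\begin{equation}\label{zeta}
\Box\zeta+g(a,\zeta)=\mathcal R,\qquad\int\big(|\nabla_y\zeta|^2+|\zeta|^{p+1}\big)\la L.
\end{equation}
Put $\mathcal E=\frac12|\nabla_y\zeta|^2+G(a,\zeta)$. We multiply by $\omega q^2\zeta_\tau$ and integrate over $\tau<\tau'$:
$$\frac1{L'}\int q^2\zeta_\tau^2+q^2(\tau')\int_{\tau=\tau'}\omega\,\mathcal E=\int\omega\big[(q^2)'\mathcal E+q^2G_aa_\tau+q^2\mathcal R\zeta_\tau\big].$$
The right hand side is $\la L^{3/2}+\|\mathcal R\|_2\|q\zeta_\tau\|_2$. Hence, with norms over $0<s<L'$,
\begin{equation}\label{tau}
\|q\zeta_\tau\|_2\la L^{5/4}+L\|\mathcal R\|_2.
\end{equation}

We apply this first with $\zeta=z$, $\mathcal R=N$ and $L'=3L$. From now on all norms are taken over $0<s<2L$. We get $\|qz_\tau\|_2\la L^{3/2}$. The same identity gives $\|\nabla_yz(\tau')\|_{L^2_{s,y}}\la L$ for a.e.\ $\tau'$ with $q(\tau')=1$. Since $\|z(\tau')\|_{L^2_{s,y}}\la L$ and $\|z_s(\tau')\|_{L^2_{s,y}}\la1$, the Sobolev inequality in $(s,y)$ yields $\|z1_S\|_6\la L$. Thus
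\begin{equation}\label{N13}
\|N\|_3\la L^2,\qquad\|\nabla_yN\|_1\la\int\big(\zz^2+\zz|\nabla_yz|\big)1_S\la L.
\end{equation}

\vspace{0.1cm}

\emph{Step 2: removal of the oscillating term.} The primitive $\tilde N_1=\int_0^\theta\tilde N\,d\theta'$ is periodic in $\theta$ and satisfies \eqref{Nbounds}. Let $N_1=\tilde N_1(\Lambda\tau,\tau,y,z)$. Then
$$\de_\tau N_1=\Lambda N+N_2,\qquad|N_2|\la\big(L^{1/2}\zz^2+\zz|z_\tau|\big)1_S,$$
and therefore
$$\|N_1\|_{L^\infty_{s,\tau}L^1_y}\la L,\qquad\|N_2\|_{L^2_{s,\tau}L^1_y}\la L^2.$$
An integration by parts in $\tau$ gives \eqref{osc}.

Let $\mathcal P$ be the convolution in $y$ with a standard mollifier of width $L^{-7}$. Its norm from $L^1$ to $H^2$ is $O(L^{21})$. Put
$$\beta=\frac1{2\Lambda}\int_0^s\mathcal PN_1\,ds',\qquad\zeta=z-\beta.$$
For each $(s,\tau)$ we have $\|\beta\|_{H^2_y}+\|\beta\|_{L^\infty_y}+\|\beta_s\|_{L^2_y}\la L^{-1}$. Hence $\|\zeta_s\|_2\la1$, and $\zeta$ satisfies \eqref{zeta} with $L'=2L$ and
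$$\mathcal R=(N-\mathcal PN)-\Lambda^{-1}\mathcal PN_2+\Delta_y\beta+g(a,\zeta)-g(a,z).$$
By \eqref{N13} and interpolation between $L^1$ and $L^3$,
$$\|N-\mathcal PN\|_2\la(L^{-7}L)^{1/4}(L^2)^{3/4}=1.$$
The next two terms are $\la1$ in $L^2$ as well. So is the last difference, which is $\la|\beta|(1+|z|^{(p+1)/2})$ pointwise. Thus $\|\mathcal R\|_2\la1$, and \eqref{tau} improves to
\begin{equation}\label{tau2}
\|q\zeta_\tau\|_2\la L^{5/4}.
\end{equation}

\vspace{0.1cm}

\emph{Step 3: the multiplier identity.} Let $\rho=L^{1/6}$. We may assume $\rho\ge2Q$, since otherwise \eqref{gain} follows from \eqref{zflux} and \eqref{slice}. Let $\psi(r)=\sqrt{1+r^2}$, $\omega=(1-s/2L)_+$ and
$$m=\omega(s)\,q(\tau)\,\chi\Big(\frac{|y-Y(\tau)e_1|}{\rho^2}\Big)\,\psi'\Big(\frac{y_2-c_0}\rho\Big).$$
We write $\de_j=\de_{y_j}$ and $M=m\de_2+\frac12\de_2m$. Let $M_s$ and $M_\tau$ be the same operator with $m_s$ and $m_\tau$ in place of $m$. We multiply the equation in \eqref{zeta} by $M\zeta$. Since $M$ is antisymmetric, we get
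\begin{multline}\label{morawetz}
\int\Big[\de_2m\Big(|\de_2\zeta|^2+\frac12K(a,\zeta)\Big)-m\,G_a\,\de_2a\Big]\\
=\int\Big[\frac14\zeta^2\Delta_y\de_2m-\de_1m\,\de_1\zeta\,\de_2\zeta+\zeta_sM_\tau\zeta+\zeta_\tau M_s\zeta+\mathcal RM\zeta\Big].
\end{multline}

By condition (3) and lemma \ref{average}, $-mG_a\de_2a\ge0$. The part of $\de_2m$ which contains $\psi''$ is non-negative, and it is at least $cq/\rho$ on $(0,L)\times\mathcal T$. The rest of $\de_2m$ is $O(\rho^{-2})$, and so is $\de_1m$. These two contribute $\la L\rho^{-2}=L^{2/3}$.

Since $\zeta^2\le\rho^{-3/2}+\rho^{3/2}|\zeta|^{p+1}$, every weight $w\ge0$ satisfies
$$\int w\zeta^2\la L\big(\rho^{-3/2}\|w\|_{L^\infty_{s,\tau}L^1_y}+\rho^{3/2}\|w\|_\infty\big).$$
Recall that $|\psi^{(j)}(r)|\le C\langle r\rangle^{-3}$ for $2\le j\le4$. For $w=|\Delta_y\de_2m|$ the two norms are then $O(1)$ and $O(\rho^{-3})$. The first term on the right of \eqref{morawetz} is therefore $\la L\rho^{-3/2}=L^{3/4}$. For $w=|\de_2m|^2$ the two norms are $O(\rho)$ and $O(\rho^{-2})$, and hence $\|M\zeta\|_2\la L^{1/2}$. In the same way,
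$$\|q^{-1}M_s\zeta\|_2\la L^{-1/2},\qquad\|M_\tau\zeta\|_2\la(1+|\dot Y|\rho^{-2})L^{1/2}\la L^{2/3}.$$
By \eqref{tau2}, the last three terms in \eqref{morawetz} are $\la L^{3/4}$. We conclude that
\begin{equation}\label{Kbound}
\int_0^L\!\!\int_{\mathcal T}q\,K(a,\zeta)\la\rho L^{3/4}=L^{11/12}.
\end{equation}

\vspace{0.1cm}

\emph{Step 4: conclusion.} Let $\kappa=L^{-1/72}$. Lemma \ref{average} gives $|\zeta|^{2p-2}\la\kappa^2+\kappa^{-2}K(a,\zeta)$, as one sees by separating $|\zeta|\le\kappa$ from $|\zeta|>\kappa$. On the part of $(0,L)\times\mathcal T$ where $q\ge\kappa^2$, we deduce from \eqref{Kbound} and the bound on $\beta$ that
$$\int|z|^{2p-2}\la\kappa^2L+\kappa^{-4}L^{11/12}=2\kappa^2L,$$
while $\int z_s^2\la1$. On the part where $q<\kappa^2$ we have $\int z_s^2\la\kappa^2$ by \eqref{zflux}, and $\int|z|^{2p-2}\la L$ by \eqref{slice}. The Cauchy--Schwarz inequality on each part gives \eqref{gain}.
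\hfill$\Box$

\section{The comparison profile}\label{secprofile}

We shall divide the half line $\tau\ge0$ into consecutive \emph{stages} $n=n_0,n_0+1,\dots$, and each stage into intervals called \emph{cells}. In stage $n$ we put $L=2^n$. Each cell has a scale $h$. The \emph{local variables} of the cell are obtained by dividing $y$ by $h$ and $\tau$ by $h^2$, up to a translation in $\tau$, while $s$ is unchanged. At the same time we multiply $u,z,a,b$ by $h^{2/(p-1)}$, and the profile $\Theta$ by $h$.

This change preserves the nonlinear equation, the norm $\|\Theta_s(\tau)\|_{L^2_{s,y}}$, and the norm $\|(\Box+W)\Theta\|_{L^1_\tau L^2_{s,y}}$, where $W=c_pa^{p-1}$. It multiplies the integrals in \eqref{flux} by $h^{2\nu}$.

\begin{prop}\label{profile}
Assume $\nu\le1/100$. There is $\delta>0$ such that, for all large $n_0$, one can find cells, a function $a(\tau,y)$ and a real function $\Theta(s,\tau,y)$ with the following properties. Stage $n$ has $O(n)$ cells, with scales $L^{25}\le h\le2^{26}L^{26}$. On each cell, $\Theta$ is smooth and rapidly decreasing in $s$. Moreover:
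\begin{enumerate}
\item[(i)] in local variables, $a$ is an $(L,L^\nu)$-screen, $\Theta$ is supported in at most two $(L,L^\nu)$-tubes, $|\Theta_{s\tau}|\le L^2$, and
$$|\Theta|+|\Theta_s|\le L^{\nu-1/2}\ \ \forall s,\qquad|\Theta|+|\Theta_s|\le L^{\nu+1/2}s^{-2}\ \ \forall s\ge6L;$$
\item[(ii)] the norm $\|(\Box+W)\Theta\|_{L^1_\tau L^2_{s,y}}$ on each cell, and the $L^2_{s,y}$ norm of the jump of $\Theta_s$ at its right end, are $O(L^{-\delta})$;
\item[(iii)] there is $u_0\in C_0^\infty((0,\infty)\times\R^2)$ such that, as $n_0\to\infty$,
$$\|\de_su_0\|_2\to1,\qquad\|\de_su_0-\Theta_s|_{\tau=0}\|_2\to0,\qquad\int\ee(u_0)\to0;$$
\item[(iv)] in the original variables, stage $n$ has a cell $I_n\subset[L^{52},CL^{52}]$ of length $L^{52}/2$, on which $\|\Theta_s(\tau)\|_2\le1$ and $\Theta$ is supported in $|y|\le L^{26+\nu}$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof.}
In stage $n$ we put
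$$h_n=L^{26},\qquad R=L^\delta,\qquad\mu=\mu_n=R^J,$$
where $J\ge2$ is an absolute constant, fixed in Step 5. We write $R^{O(1)}$ for a power of $R$ whose exponent depends only on $J$. We choose $\delta$ so small that the finitely many such powers below are at most $L^\nu$. Next we choose a small $\epsilon_1>0$ depending on $\delta$. Finally $n_0$ is so large that constants and fixed powers of $n$ are absorbed by small powers of $R$.

We fix a real $\varphi\in C_0^\infty((1-\epsilon_1,1+\epsilon_1))$ with $\pi\int k^2\varphi^2dk=1$, and we look for
$$\Theta=\mathrm{Re}\int e^{-\ii ks}\phi_k(\tau,y)\varphi(k)\,dk.$$
Then $\|\Theta_s\|_2^2=\pi\int k^2\varphi^2\|\phi_k\|_2^2dk$, and $\Box+W$ acts on $\phi_k$ as the Schr\"odinger operator
$$\mathcal S_k=-2\ii k\de_\tau-\Delta_y+W.$$

\vspace{0.1cm}

\emph{Step 1: the cells and the two axes.} A stage is a succession of \emph{steps}. Each step changes a width $h$ into $\ell h$, where $\ell\in\{\frac12,1,2\}$. Stage $n$ starts from $h=h_n$ with one step with $\ell=1$. Then it repeats three times a sequence of $n$ halvings followed by $n$ doublings. It ends with $26$ doublings, which lead to $h_{n+1}$.

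A step which starts from $h$ consists of seven cells of scale $h$. In local variables these are three \emph{thin} cells of length $1/\mu$, a \emph{flight} of length $\ell$, and three more thin cells of length $1/\mu$. The flight of the first step is called the \emph{splitter}, and its midpoint is $\tau_n^*$. The three instants $\tau_n^1<\tau_n^2<\tau_n^3$ at which the width equals $h_n/L$ are the \emph{foci}. The gaps between the foci, and the length of the stage, are comparable to $h_n^2$.

We work in the original variables for the rest of this step. Let $Y_0$ be the continuous function which equals $\mu_n|\tau-\tau_n^*|/h_n$ on $[\tau_{n-1}^3,\tau_n^1]$ and is affine on $[\tau_n^1,\tau_n^3]$. Here $\tau^3_{n_0-1}=0$. Let $T_n\ge0$ be the tent function which is supported in $[\tau_n^1,\tau_n^3]$, has its peak at $\tau_n^2$, and satisfies $\frac12\int\dot T_n^2=L$. In stage $n$ we put
$$Y_-=-Y_0,\qquad Y_+=Y_0+T_n.$$
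Then $|\dot Y_0|\le C\mu/h_n$ and $|\dot Y_\pm|\le C\sqrt L/h_n$. Outside the splitter, $Y_+-Y_-\ge\mu h_n$ and the functions $Y_\pm$ are affine on each cell. We define the delays and the phases
$$D_-=\frac12\int_0^\tau\dot Y_0^2,\qquad D_+=D_-+\frac12\int(\dot Y_+^2-\dot Y_0^2),\qquad\sigma_\pm=\dot Y_\pm(y_1-Y_\pm)+D_\pm,$$
where the second integral runs from the beginning of the current stage to $\tau$. Since $\dot Y_0$ is constant on the support of $T_n$, we have $D_+-D_-=L$ at the end of the stage. Also $D_-\le Cn\mu^2$. Hence $|\sigma_\pm|\le2L$ where $|y_1-Y_\pm|\le2Rh$, and there $|\sigma_\pm|\le R^{O(1)}$ during the first step.

The phases are unchanged in local variables, which we use from now on. Where $Y_\pm$ is affine, every function $A$ satisfies the Galilean identity
\begin{equation}\label{galilei}
(-2\ii k\de_\tau-\Delta_y)\big[e^{\ii k\sigma_\pm}A(\tau,y-Y_\pm e_1)\big]=e^{\ii k\sigma_\pm}\big[(-2\ii k\de_\tau-\Delta_y)A\big](\tau,y-Y_\pm e_1).
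\end{equation}

\vspace{0.1cm}

\emph{Step 2: the screens.} Each group of three thin cells acts as a lens. To its cells we assign the polynomials
$$y_1^2+1,\qquad\tfrac12(y_2+3R)^2,\qquad\tfrac12(y_2-3R)^2,$$
whose sum is $|y|^2+9R^2+1$. Each of them is positive on the square $|y_1|,|y_2|\le2R$. On this square it can be written as $(a_1(y_1)a_2(y_2))^{p-1}$, where $a_1,a_2\in C_0^\infty((-5R,5R))$ are non-negative and their derivatives up to order four are $R^{O(1)}$. We can arrange that $a_2$ is non-decreasing to the left of some point $c_0$ and non-increasing to its right. Indeed, for the first polynomial we take $a_2=\chi(y_2/2R)$. The other two are monotone on $[-2R,2R]$, and we place the maximum at $c_0=\pm3R$.

Let $a_0(\tau)\ge0$ be a rescaled fixed bump, supported in the middle third of the cell, with $c_p\int a_0^{p-1}=1/\ell$. On the cell we put
$$a=a_0(\tau)\sum_\pm a_1(y_1-Y_\pm)\,a_2(y_2).$$
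The two terms have disjoint supports. Let $W_0(\tau,y)$ be the product of $c_pa_0^{p-1}$ and the polynomial. Then $W(\tau,y+Y_\pm e_1)=W_0(\tau,y)$ for $|y|\le2R$.

On the flights other than the splitter we put $a=0$. For the splitter we fix $w=\alpha^{p-1}$, with $\alpha\in C_0^\infty((-1,1))$ even and non-negative. Let $\mathsf u(k,r)$ be the solution of $-\mathsf u''+w\mathsf u=k^2\mathsf u$ which equals $e^{\ii kr}+\mathsf r(k)e^{-\ii kr}$ for $r\le-1$ and $\mathsf t(k)e^{\ii kr}$ for $r\ge1$. The matrix
$$\mathsf S(k)=\begin{pmatrix}\mathsf r&\mathsf t\\ \mathsf t&\mathsf r\end{pmatrix}$$
is unitary and smooth in $k$. We choose $w$ so that $|\mathsf t(1)|^2=\frac12$. This is possible because a narrow bump of integral $3$ has $|\mathsf t(1)|^2$ close to $\frac4{13}$, and its height can be lowered continuously to zero. On the splitter $|\tau|\le\frac12$ we put
$$a=\big(\mu^2w(\mu y_1)/c_p\big)^{1/(p-1)}\chi(y_2/2R)\,\chi(8\tau).$$
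In every cell, $a$ is an $(L,L^\nu)$-screen.

\vspace{0.1cm}

\emph{Step 3: the Gaussian beam.} We define $\Gamma(k,\tau,y)$, continuous in $\tau$ in the original variables and rescaled like $\Theta$. It starts from $\pi^{-1/2}e^{-|y|^2/2}$ and solves
$$2\ii k\Gamma_\tau+\Delta_y\Gamma=0\ \text{ on the flights},\qquad2\ii k\Gamma_\tau=W_0\Gamma\ \text{ on the thin cells}.$$
On the flights and between the steps it has the form
$$\Gamma=\pi^{-1/2}\xi^{-1}\exp\Big(\frac{\ii\eta}{2\xi}|y|^2-\frac{\ii\vartheta}{2k}\Big),\qquad\mathrm{Im}(\bar\xi\eta)=1,\quad0\le\vartheta\le Cn^2R^2,$$
with $\vartheta$ independent of $k$. A flight replaces $\xi$ by $\xi+\ell\eta/k$, and a lens replaces $\eta$ by $\eta-\xi/(k\ell)$. The passage to the next local variables replaces $(\xi,\eta)$ by $(\xi/\ell,\ell\eta)$. Thus one step acts on $(\xi,\eta)$ by the matrix
$$M_\ell=\begin{pmatrix}(1-k^{-2})/\ell&k^{-1}\\-k^{-1}(2-k^{-2})&(1-k^{-2})\ell\end{pmatrix}.$$
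It is real, has determinant one, and is within $C\epsilon_1$ of the rotation $M_*$ obtained for $k=1$. Hence $M_\ell=\cos\theta+M'\sin\theta$ for some $\theta$, with $M'^2=-1$ and $\|M'-M_*\|\le C\epsilon_1$. Consequently $\|M_\ell^j\|\le1+C\epsilon_1$ for all $j\ge0$.

A stage is a product of eight such powers, and there are $O(n^2)$ steps up to stage $n$. So $\xi$, $\eta$ and their first two derivatives in $k$ are $O(n^4(1+C\epsilon_1)^{8n})$. This is at most $R^{1/2}$ if $\epsilon_1$ is small. Then also $|\xi|\ge1/|\eta|\ge R^{-1/2}$. Since $|\Gamma|=\pi^{-1/2}|\xi|^{-1}e^{-|y|^2/2|\xi|^2}$, the function $\Gamma$ has norm one in $L^2_y$. Together with its gradient, it is $O(e^{-cR})$ in $L^2(|y|\ge R/2)$.

We put $\tilde\Gamma=\chi(|y|/R)\Gamma$. Its derivatives of order at most two in $k$ and $y$ are bounded by $R^{C_1}$, with $C_1$ independent of $J$. The same holds for $\de_\tau\tilde\Gamma$ on the flights.

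\vspace{0.1cm}

\emph{Step 4: the definition of $\phi_k$.} Define unit vectors $P_n=(P_n^+,P_n^-)\in\mathbf C^2$ by
$$P_0=(1,0),\qquad P_{n+1}=\begin{pmatrix}e^{\ii k2^n}&0\\0&1\end{pmatrix}\mathsf S(k)P_n.$$
By induction, $P_n=\sum_{0\le j<2^n}e^{\ii kj}c_{n,j}(k)$, where each $c_{n,j}$ has only one non-zero component, and this is a product of $n$ entries of $\mathsf S$. These entries have modulus at most $2^{-1/2}+C\epsilon_1$. If $\epsilon_1$ is small, then
\begin{equation}\label{coeff}
|\de_k^ic_{n,j}|\le RL^{-1/2},\qquad i=0,1,2.
\end{equation}
In stage $n$, outside the splitter, we put
\begin{equation}\label{phi}
\phi_k=\sum_\pm P^\pm e^{\ii k\sigma_\pm}\tilde\Gamma(k,\tau,y-Y_\pm e_1),
\end{equation}
where $P=P_n$ before the splitter and $P=\mathsf SP_n$ after it.

On the splitter we write $\mathsf u=\theta_+e^{\ii kr}+\theta_-e^{-\ii kr}$, with $\theta_\pm=\frac12e^{\mp\ii kr}(\mathsf u\pm\mathsf u'/\ii k)$. Thus $(\theta_+,\theta_-)$ equals $(1,\mathsf r)$ for $r\le-1$ and $(\mathsf t,0)$ for $r\ge1$. Let $\Gamma_\pm=\tilde\Gamma(k,\tau,y\mp\mu\tau e_1)$ and
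$$\Phi=e^{\ii k(D_-(\tau_n^*)-\mu^2\tau/2)}\sum_\pm\theta_\pm(k,\mu y_1)\,e^{\pm\ii k\mu y_1}\,\Gamma_\pm.$$
On the splitter we put
$$\phi_k=P_n^-\Phi(\tau,y_1,y_2)+P_n^+\Phi(\tau,-y_1,y_2).$$
This agrees with \eqref{phi} at $\tau=\pm\frac12$.

\vspace{0.1cm}

\emph{Step 5: proof of \textup{(ii)}.} We estimate $\mathcal S_k\phi_k$ uniformly in $k$, using \eqref{galilei}. On an ordinary flight only the cutoff contributes, and the error is $O(e^{-cR})$. On a thin cell the error comes from $\Delta_y\tilde\Gamma$, so it is at most $R^{C_1+2}/\mu$ in $L^1_\tau L^2_y$.

On the splitter the error is $O(e^{-cR})$ outside the strip $|y_1|\le1/\mu$. Inside the strip, $\Phi$ is supported in $|\tau|\le3R/\mu$, $|y_2|\le2R$, where $W=\mu^2w(\mu y_1)$. The terms of $\mathcal S_k\Phi$ in which $\Gamma_\pm$ is differentiated are $O(\mu R^{C_1})$. Up to a factor of modulus one, the others are
$$\sum_\pm\Gamma_\pm\,(-\de_1^2+W-k^2\mu^2)\big[\theta_\pm(k,\mu y_1)e^{\pm\ii k\mu y_1}\big].$$
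The two coefficients of $\Gamma_\pm$ are $O(\mu^2)$, and their sum vanishes by the equation for $\mathsf u$. Since $\tilde\Gamma$ is even in $y_1$, we have $|\Gamma_+-\Gamma_-|\le2R^{C_1}/\mu$ in the strip. So these terms are $O(\mu R^{C_1})$ too. The error in $L^1_\tau L^2_y$ is therefore at most $R^{C_1+2}\mu^{-1/2}$. We fix $J=2C_1+6$, and all these errors are $O(R^{-1})$.

It remains to consider the jumps. A change of the cutoff radius gives $O(e^{-cR})$. At the end of a stage, the delay $D_+-D_-=L$ is transferred to $P_{n+1}$ and produces no jump. At a focus the slopes change by $O(\sqrt L/h_n)$ in the original variables, while the beams have radius $O(Rh_n/L)$. So $\sigma_\pm$ changes by $O(RL^{-1/2})$ on their supports, and this is $O(R^{-1})$. Plancherel's theorem in $s$ now gives (ii).

\vspace{0.1cm}

\emph{Step 6: proof of \textup{(i)}, \textup{(iii)} and \textup{(iv)}.} On every cell $\phi_k=\sum_\pm P^\pm e^{\ii k\sigma_\pm}A_\pm$, where $|\de_k^iA_\pm|\le R^{O(1)}$ for $i\le2$. On the splitter we read this with $\sigma_\pm=0$, and we use the single tube $|y|\le L^\nu$. We expand $P^\pm$, use \eqref{coeff}, and integrate by parts twice in $k$:
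\begin{equation}\label{pulses}
|\Theta|+|\Theta_s|\le R^{O(1)}L^{-1/2}\sum_\pm\sum_{0\le j<L}\langle s-\sigma_\pm-j\rangle^{-2}.
\end{equation}
Here $|\sigma_\pm|\le2L$, and each term is present only on the support of $A_\pm$. Since also $|\de_\tau\phi_k|\le R^{O(1)}L$, we obtain (i).

At $\tau=0$ the two beams are disjoint, so $\|\Theta_s\|_2\to1$ as $n_0\to\infty$. There $|\sigma_\pm|\le R^{O(1)}$. By \eqref{pulses}, the $L^2$ norms of $\Theta$ and $\Theta_s$ outside $2\le s\le6L$ are at most $R^{O(1)}L^{-1/2}$. Let $u_0$ be $\Theta|_{\tau=0}$ times a cutoff in $s$ which equals $1$ on $[2,6L]$, is supported in $[1,7L]$, and has bounded derivative. In the original variables
$$\|u_0\|_2\le C,\qquad\|u_0\|_\infty+\|\nabla_yu_0\|_2\le R^{O(1)}/h_{n_0}.$$
This proves (iii).

Finally, let $I_n$ be the flight of the second step of stage $n$. It lies before the first focus, so $|Y_\pm|\le C\mu h_n$ on it in the original variables. The two beams are disjoint, hence $\|\phi_k\|_2\le1$. This gives (iv).
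\hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{secmain}

We choose $p_0\in(5/2,3)$ so that $(53C_0+1)\nu\le1/200$ for $p_0<p<3$, where $C_0\ge1$ is the constant of proposition \ref{smooth}. We fix such a $p$, and take $a$, $\Theta$ and $u_0$ from proposition \ref{profile}. In this section $o(1)$ denotes a quantity which tends to zero as $n_0\to\infty$, uniformly in all other parameters.

In the local variables of each cell of stage $n$ we set
$$b=a\cos\Lambda\tau,\qquad\Lambda=L^{25}.$$
In the original variables, the contribution of this cell to $\int(\ee(b)+b_\tau^2)\,d\tau dy$ is at most
$$CL^{5\nu}h^{-2\nu}(1+\Lambda^2h^{-2})\le CL^{-45\nu},$$
because $h\ge L^{25}$. The sum over all the cells is $o(1)$.

For $n_1>n_0$, let $b^{n_1}$ be the part of $b$ which belongs to the stages $n\le n_1$. Let $u^{n_1}$ be the solution given by lemma \ref{goursat} with data $b^{n_1}$ and $u_0$. By (iii),
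\begin{equation}\label{size}
\mathcal F=1+o(1),\qquad E(u^{n_1})=1+o(1).
\end{equation}
We put $z=u^{n_1}-b^{n_1}$ for $s>0$, $\tau\ge0$, and
$$\mathcal J(\tau)=\int_0^\infty\!\!\int_{\R^2}z_s\Theta_s\,dyds.$$
Since $z\in H^1_{loc}$, the function $z_s=u^{n_1}_s$ is weakly continuous in $\tau$, and the first bound in \eqref{flux} holds for every $\tau$. By (iii), $\mathcal J(0)=1+o(1)$. We claim that
\begin{equation}\label{pairing}
\mathcal J(\tau)=1+o(1)\quad\text{throughout the stages }n_0\le n\le n_1.
\end{equation}

On a cell, we test \eqref{zeq} against $\Theta_s$ and integrate by parts in $s$. There are no boundary terms, since $z=0$ on $s=0$. Recalling that $a$ does not depend on $s$, we obtain
\begin{equation}\label{deriv}
2\mathcal J'=\int z_s\,(\Box+W)\Theta+\int\big(g_z(a,z)-W\big)z_s\Theta+\int N\Theta_s.
\end{equation}
By \eqref{flux} and (ii), the first term contributes $O(L^{-\delta})$ to the variation of $\mathcal J$ over the cell. So does the jump at the end of the cell.

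We estimate the other two terms in local variables. The pairing in the original variables equals $h^{-\nu}\le1$ times the local one, so this is sufficient. Since $h^{2\nu}\le CL^{52\nu}$, the bounds \eqref{flux} imply \eqref{zflux} with $Q=L^{53\nu}$. Moreover $\Lambda\ge(6L)^{24}$. Thus proposition \ref{smooth} applies with $6L$ in place of $L$, for each of the tubes which support $\Theta$.

By lemma \ref{average}, \eqref{gain} and (i),
$$\int_{s<6L}|g_z-W|\,|z_s|\,|\Theta|\le CQ^{C_0}L^{\frac12-\frac1{72}}L^{\nu-\frac12}\le CL^{-1/120}.$$
By \eqref{osc} and (i),
$$\Big|\int_{s<6L}N\Theta_s\Big|\le CQ^{C_0}L^{-18}.$$
For $s>6L$ we use \eqref{zflux}, \eqref{slice} and the decay in (i):
$$\int_{s>6L}\big(|z|^{p-1}|z_s||\Theta|+|N||\Theta_s|\big)\le CQ^{C_0}\big(L^{\nu-1}+L^{\nu-\frac12}\big).$$
Hence $\mathcal J$ changes by $O(L^{-\delta}+L^{-1/120})$ over each cell. Stage $n$ has $O(n)$ cells and $L=2^n$, so the sum of these changes is $o(1)$. This proves \eqref{pairing}.

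Let $I_n$ be the cell in (iv), and put, in the original variables,
$$\mathcal D_n=\{\tau\in I_n,\ \sqrt L\le s\le6L,\ |y|\le L^{26+\nu}\}.$$
By (i), the $L^2_{s,y}$ norm of $\Theta_s$ on $\{0<s<\sqrt L\}\cup\{s>6L\}$ is $O(L^{2\nu-1/4})$. Therefore \eqref{flux} and \eqref{pairing} give
\begin{equation}\label{local}
\int_{\mathcal D_n}\de_su^{n_1}\,\Theta_s\ge(1-o(1))|I_n|,\qquad n_0\le n\le n_1.
\end{equation}

Now we let $n_1\to\infty$. By \eqref{size}, a subsequence of $u^{n_1}$ converges weakly in $H^1_{loc}(\R^{1+3})$ and strongly in $L^4_{loc}$. The limit $u$ is a weak solution whose energy is at most $1+o(1)$ for a.e.\ $t$. Since $p+1\le2p\le6$, we have $f(u)\in L^\infty_tL^2_x$. By the linear theory, $u$ is continuous in the energy space, so it is a solution of \eqref{nlw} with $E(u)\le1+o(1)$.

The sets $\mathcal D_n$ are bounded, so $u$ satisfies \eqref{local} for all $n\ge n_0$. By (iv) and the Cauchy--Schwarz inequality,
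$$\int_{\mathcal D_n}u_s^2\ge(1-o(1))|I_n|.$$
On $\mathcal D_n$ the time $t=\tau+s/2$ ranges over an interval of length at most $|I_n|+3L$. Also $u_s^2=\frac14(u_t-u_{x_3})^2\le\frac12|\nabla_{t,x}u|^2$. Hence there is a time $t_n\approx L^{52}$ such that
$$\frac12\int_{\{x:\,(t_n,x)\in\mathcal D_n\}}|\nabla_{t,x}u(t_n,x)|^2dx\ge1-o(1).$$
For $n_0$ large, the right hand side is positive and at least $(1-\ep)E(u)$.

On $\mathcal D_n$ we have $x_3\ge t/2$ and $|y|\le t^{3/5}$, and
$$t-|x|\ge s-\frac{|y|^2}{2x_3}\ge\sqrt L-L^{2\nu}\ge c\,t^{1/104}.$$
This proves \eqref{beam} with $E=E(u)$. Finally, the scaling $u\to\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ multiplies the energy by $\lambda^{(5-p)/(p-1)}$. It changes the bounds on $|y|$ and $t-|x|$ only by constant factors, so the rescaled sets still lie in $\Omega(t)$ for large $t$. Thus every $E>0$ is attained.
\hfill$\Box$

\section{Applications}\label{secappl}

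To deduce corollary \ref{noscatt} we need the following standard fact.

\begin{lem}\label{free}
If $v$ is a free wave with data in $\dot H^1\times L^2$, then
$$\lim_{t\to\infty}\int_{\Omega(t)}|\nabla_{t,x}v|^2dx=0.$$
\end{lem}

\noindent{\bf Proof.}
If the data have compact support, then $v$ vanishes for $|x|<t-C$ by the Huygens principle. It therefore vanishes on $\Omega(t)$ for large $t$. The general case follows by density and conservation of energy.
\hfill$\Box$

\vspace{0.1cm}

\noindent{\bf Proof of corollary \ref{noscatt}.}
By lemma \ref{free} and \eqref{beam},
$$\limsup_{t\to\infty}\frac12\int_{\R^3}|\nabla_{t,x}(u-v)|^2dx\ge\limsup_{t\to\infty}\frac12\int_{\Omega(t)}|\nabla_{t,x}u|^2dx\ge(1-\ep)E(u),$$
so \eqref{scatt} fails for every $v$.

Next we fix $A>0$. For large $t$, the sets $\Omega(t)$ and $\{|x|>t-A\}$ are disjoint. The energy in the second set has a limit as $t\to\infty$. By conservation of energy and \eqref{beam}, this limit is at most $\ep E(u)$. Hence $E_{rad}(u)\le\ep E(u)$. Since $\ep$ is arbitrary, \eqref{reverse} holds for no $c>0$.
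\hfill$\Box$

\end{document}
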